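# The conjectures of Hajós, Gallai and Bondy hold asymptotically for graphs of large minimum degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ there is a constant $d$ such that every Eulerian graph with $n$ vertices and minimum degree at least $d$ decomposes into at most $(1/2+\varepsilon)n$ cycles. This asymptotically sharp form of Hajós' conjecture was previously known only for minimum degree linear in $n$. Under the same constant degree condition we obtain the optimal constant $3/2$ in the Erdős–Gallai problem, and the asymptotic forms of Gallai's path decomposition conjecture and Bondy's small cycle double cover conjecture.

## 1. Introduction

Graphs are finite and simple, and *Eulerian* means that all degrees are even. We consider four conjectures about $n$-vertex graphs.

- **Hajós** (see [10]): an Eulerian graph decomposes into at most $(n-1)/2$ cycles.
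- **Erdős–Gallai** (see [5]): every graph decomposes into $O(n)$ cycles and edges.
- **Gallai** (see [10]): a connected graph decomposes into at most $\lceil n/2\rceil$ paths.
- **Bondy** [1]: a bridgeless graph has a cycle double cover with at most $n-1$ cycles.

### Previous results

Hajós' conjecture is known for special classes, such as projective-planar graphs (Fan and Xu [6]) and graphs of pathwidth at most 6 (Fuchs, Gellert and Heinrich [7]). For general Eulerian graphs, Conlon, Fox and Sudakov [3] obtained $O(n\log\log n)$ cycles, and Bucić and Montgomery [2] obtained $O(n\log^* n)$. Recent preprints of OpenAI [12] and Kim [9] prove the Erdős–Gallai conjecture, and hence Hajós' bound up to a constant factor. For paths, the best general bound is $2n/3$ (Dean and Kouider [4], Yan [15]).

Girão, Granet, Kühn and Osthus [8] obtained the sharp leading constants for graphs of minimum degree $\Omega(n)$. They proved that $n/2+o(n)$ cycles, $3n/2+o(n)$ cycles and edges, and $n/2+o(n)$ paths suffice in the respective problems.

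### New results

We replace linear minimum degree by a constant independent of $n$.

**Theorem 1.** For every $\varepsilon\in(0,1/2)$ there is $d$ such that every $n$-vertex Eulerian graph decomposes into at most
$$(1/2+\varepsilon)n+2d\cdot|\{v:\deg v<d\}|$$
cycles. In particular, $(1/2+\varepsilon)n$ cycles suffice if the minimum degree is at least $d$.

**Theorem 2.** For every $\varepsilon>0$ there is $d$ such that every $n$-vertex graph $G$ of minimum degree at least $d$ has the following properties.

(a) $G$ decomposes into at most $(3/2+\varepsilon)n$ cycles and edges.

(b) If $G$ is bridgeless, it has a cycle double cover with at most $(1+\varepsilon)n$ cycles.

**Theorem 3.** An $n$-vertex graph with a dominating set of size $\gamma$ decomposes into $n/2+O(\sqrt{n\gamma})$ paths. Hence $n/2+O(n\sqrt{\log\delta/\delta})$ paths suffice if the minimum degree is $\delta\ge2$.

All leading constants are optimal. Disjoint unions of odd cliques show this for Theorems 1, 2(b) and 3. Erdős's examples $K_{2j+1,n-2j-1}$ [5] show it for Theorem 2(a).

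Theorem 1 contains the Erdős–Gallai conjecture, and its proof does not assume the results of [9, 12]. We do not prove the exact conjectures of Hajós, Gallai or Bondy. A bound of $(1/2+o(1))n$ cycles without any degree condition would already imply Hajós' conjecture, as one sees by gluing copies of a counterexample at a vertex.

### Method

We divide the vertices into degree scales and charge almost every vertex $1/2$, at its own scale only. At high scales this pays for an asymptotically optimal decomposition of expanders (Lemma 9). At the lowest scale it pays for an unbalanced bipartite graph (Lemma 7). The remaining edges are absorbed into a negligible number of cycles (Lemma 5).

Splitting into robust expanders and closing Lovász's paths through random vertex sets follow [2]. The degree potential, shifted degree windows, depth-first splitting and sparse random reservoirs also appear in [9].

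## 2. Preliminaries

Write $|G|$ for the order of $G$, and $\operatorname{odd}(G)$ for its number of odd-degree vertices. Let $f(G)$ be the least number of cycles and single edges in a decomposition of $G$. To *discard* an edge is to use it as a single edge. An Eulerian graph decomposes into at most $f(G)$ cycles, because the single edges form an Eulerian graph. Logarithms are natural.

We use Chernoff's bound, Hall's theorem and the following facts.

**(F1)** A graph with all degrees odd has a path decomposition in which each vertex is an end of exactly one path (Lovász [10]). By attaching pendant edges, every graph has a path decomposition with exactly one end at each odd vertex and at most two at each even vertex.

**(F2)** Let $k\ge2$. A graph of minimum degree at least $k$ has a cycle longer than $k$. So a graph $G$ with no such cycle has an orientation with outdegrees at most $k$, and has at most $k|G|$ edges. In a depth-first search (DFS) forest of such a graph, every edge joins a vertex to one of its $k$ nearest ancestors.

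**(F3)** Every vertex set of even size in a connected graph is the set of odd vertices of a subforest. Every graph has a *balanced* orientation, in which indegree and outdegree differ by at most one at each vertex.

**(F4)** (Olesker-Taylor and Zanetti [11].) Suppose every set $U$ of at most $m/2$ vertices of an $m$-vertex graph has at least $\psi|U|$ neighbours outside $U$, where $0<\psi\le1$. Then some symmetric stochastic matrix, with off-diagonal entries supported on the edges, has spectral gap $\Omega(\psi^2/\log m)$.

**(F5)** (Cheeger's inequality.) If a graph has conductance $\phi$, the second eigenvalue of its normalized adjacency matrix is at most $1-\phi^2/2$.

**(F6)** (Matrix Bernstein inequality [14].) Let $X_v$ be independent, centred, symmetric $m\times m$ matrices with $\|X_v\|\le\beta$ and $\|\sum\mathbb EX_v^2\|\le\beta$. Then $\Pr(\|\sum X_v\|\ge\theta)\le2m e^{-\theta^2/(3\beta)}$ for $0<\theta\le1$.

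**(F7)** (Local lemma.) Consider finitely many events determined by independent variables. Suppose that, for each event, the probabilities of all events sharing a variable with it sum to at most $1/4$. Then all the events can be avoided.

**Lemma 4.** Let $t$ be a large integer. Suppose some elements $v$ of an $n$-set $V$ are given sets $N_v\subseteq V$ with $|N_v|\ge t^2$. Then there is $W\subseteq V$ with $|W|\le3n/t$ such that $|N_v\cap W|\ge t$ for every such $v\notin W$.

*Proof.* Select each element with probability $2/t$, and then add every $v$ for which the condition fails. Each fails with probability at most $e^{-t/4}\le1/t$. ∎

## 3. Closing paths through a small set

Let $X$ be a vertex set and $\mathcal P$ a family of edge-disjoint paths avoiding $X$. One-vertex paths are allowed, may be repeated, and have two ends. Give each end a *list*, meaning a nonempty set of edges from that end to $X$, so that all $2|\mathcal P|$ lists are disjoint. A pair of distinct vertices $x,y\in X$ is *available* to a path if one of its lists has an edge to $x$ and the other has an edge to $y$.

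**Lemma 5.** Let $k\ge2$. Suppose each path has at most $r$ vertices and each vertex lies on at most $r$ paths. Suppose also:

$(*)$ for any family of more than $z$ of the paths, the graph of pairs available to its members has a cycle longer than $k$.

Then all but at most $r^2(z+k|X|)$ paths, each extended by one edge from each of its lists, can be assembled into at most $|\mathcal P|/k$ edge-disjoint cycles. Condition $(*)$ holds with $z=0$ if every list has more than $k$ edges.

*Proof.* Greedily split $\mathcal P$ into $r^2$ classes of vertex-disjoint paths. Consider a class with more than $z+k|X|$ paths. Assign distinct available pairs to as many of its paths as possible, and let $\Gamma$ be the graph of assigned pairs.

Either $\Gamma$ has more than $k|X|$ edges, or more than $z$ paths are unassigned and all their available pairs lie in $\Gamma$. In both cases $\Gamma$ has a cycle longer than $k$. Replacing its edges by their extended paths gives a cycle. Remove these paths and repeat.

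For the last assertion, the pairs available to a single path already form a graph of minimum degree at least $k$. ∎

**Lemma 6.** Let $r$ be a large integer. In an $n$-vertex graph, let $\mathcal P$ be a family of edge-disjoint paths of length one or two, with each vertex on at most $r$ of them. Suppose each endvertex has at least $r^{14}$ incident *spare* edges outside these paths. Then each endvertex can *spend* at most $r$ of its spare edges so that the paths and spent edges together decompose into at most $n/r$ cycles and edges.

*Proof.* Apply Lemma 4 to the spare neighbourhoods with $t=r^7$, and discard the paths meeting $W$. Give each remaining end a list of $r^3+1$ spare edges to $W$. Apply Lemma 5 with $k=r^3$, and discard the unassembled paths. Since $|\mathcal P|\le rn$, the total is at most $n/r^2+2(r+r^5)|W|\le n/r$. ∎

**Lemma 7.** Let $H$ be bipartite with classes $S,X$, and let all degrees in $S$ be even and at most $D$, where $D\ge2$. Then
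$$f(H)\le|S|/2+|S|/D+5D^4|X|.$$

*Proof.* Remove cycles longer than $D^2$ while possible. There are at most $|S|/D$ of them. Delete isolated vertices and take a DFS forest rooted in $X$. At most $|X|$ vertices of $S$ have a child, and we discard their edges.

For $x\in X$, let $S_x$ be the set of its leaf children, and let $H_x$ consist of the edges at $S_x$. By (F2), $H_x$ has at most $D^2$ vertices in $X$. Every vertex of $S_x$ is odd in $H_x-x$. Decompose $H_x-x$ by (F1) and extend every end in $S_x$ to $x$. This decomposes $H_x$ into at most $|S_x|/2$ cycles and at most $2D^2$ paths, each of length at most $2D^2$. Discard these paths. ∎

## 4. Expanders

A graph is a *$(\lambda,s)$-expander* if every vertex partition $A\cup Z\cup B$ with $|Z|\le\lambda\min(|A|,|B|)$ satisfies $e(A,B)\ge s\min(|A|,|B|)$. A one-vertex graph is an expander. Any larger one has minimum degree at least $s$.

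**Lemma 8.** Fix a positive integer $M$ and let the integer $a$ tend to infinity. Let $H$ have $h$ vertices and no cycle longer than $a^M$. Then $H$ contains edge-disjoint $(\log^{-2}a,a)$-expanders, each of order at most $3a^{M+1}$, that cover $V(H)$, have total order $(1+o(1))h$, and contain all but $O(ah\log a)$ edges.

*Proof.* Put $\ell=a^M$ and take a DFS forest. While possible, choose a deepest vertex $x$ with at least $a\ell$ proper descendants. Some union $U$ of subtrees rooted at children of $x$ has $a\ell\le|U|<2a\ell$. By (F2), the remaining edges at $U$ reach at most $\ell$ other vertices. Make these vertices, the set $U$ and these edges into a piece, and delete $U$. At the end, each remaining tree spans a piece of order at most $a\ell$. All pieces have order at most $3a\ell$, and their total order is at most $(1+1/a)h$.

Put $\lambda=\log^{-2}a$. If a piece is not an expander, take a violating partition with $1\le|A|\le|B|$. Delete the $A$–$B$ edges and split the rest into edge-disjoint pieces on $A\cup Z$ and $B\cup Z$. Repeat until all pieces are expanders.

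Starting from a piece of order $m$, the sum of $|A|$ over all splits is at most $5m\log m$. Indeed, $|A|+|Z|\le2m/3$ and $5\lambda\log m\le1$, so induction bounds the sum by
$$|A|+5(|A|+|Z|)\log(2m/3)+5(m-|A|)\log m\le5m\log m.$$
A split deletes at most $a|A|$ edges and increases the total order by at most $\lambda|A|$. The lemma follows. ∎

**Lemma 9.** Fix $\varepsilon,\eta>0$ and let $m$ be large. Every $m$-vertex $(\log^{-3}m,m^\eta)$-expander $Q$ has a subgraph $R$ of maximum degree at most $\log^{201}m$ such that every graph $J\supseteq R$ on $V(Q)$ satisfies
$$f(J)\le(1/2+\varepsilon)m+\operatorname{odd}(J).$$

*Proof.* Fix a prime $q$ with $(q+1)/(q-1)<1+\varepsilon$, and put $L=\log m$.

**Step 1: edge weights.** Colour the edges of $Q$ uniformly at random with $\sigma=\lfloor m^\eta/L^2\rfloor$ colours. Let $U,Z$ be disjoint, with $1\le|U|=u\le m/2$ and $|Z|\le L^{-3}u/2$. By expansion, at least $m^\eta u/2$ edges go from $U$ to the complement of $U\cup Z$. A given colour misses them all with probability at most $e^{-uL^2/2}$. There are at most $m^{2u}$ choices of $U,Z$. So, for some colouring, every colour class satisfies the hypothesis of (F4) with $\psi=L^{-3}/2$.

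Average the $\sigma$ resulting matrices. The average has spectral gap $\Omega(L^{-7})$, so its off-diagonal entries $x_e$ satisfy
$$x_e\le1/\sigma,\qquad\sum_{e\ni v}x_e\le1,\qquad\sum_{e\text{ leaving }U}x_e\ge2L^{-8}|U|\quad(|U|\le m/2).$$

**Step 2: the graph $R$.** Put $t=L^{200}$. Independently for each edge $e$, put $e$ into at most one of the spanning graphs $R_0,\dots,R_{q+2}$, choosing each with probability $tx_e$. Let $R$ be their union. By Chernoff's bound and a union bound, with high probability every $R_j$ has maximum degree at most $2t$ and at least $L^{192}|U|$ edges leaving each set $U$ with $|U|\le m/2$.

The expected number of $i$-cycles in $R$ is at most $m((q+3)t)^i/\sigma$. So we may also assume that $R$ has $o(m)$ cycles of length at most $g=\lfloor\sqrt L\rfloor$. We claim that
$$\text{every Eulerian subgraph of }R\text{ decomposes into }o(m)\text{ cycles.}\tag{1}$$

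First remove cycles of length at most $g$. A graph of girth greater than $g$ and minimum degree $b\ge2$ has a cycle of length at least $(b-1)(g-1)+2\ge bg/3$, by considering the neighbours of an end of a longest path. Thus, while $e>0$ edges remain, we can remove a cycle of length at least $(g/3)\max(2,e/m)$. This ends after $O(m\log t/g)=o(m)$ steps, proving (1).

**Step 3: a vertex partition.** Assign the vertices independently and uniformly to $q^2$ parts. Put $p=q^{-2}$ and $\rho=L^{-17}$. Fix a part $W$ and one $R_j$, and write $d(v)$ for degrees in $R_j$. With high probability $|W|=(1+o(1))pm$, and every vertex $v$ has $d_W(v)\ge(1-\rho)p\,d(v)\ge L^{191}$ neighbours in $W$.

Let $N$ be the normalized adjacency matrix of $R_j$, with top unit eigenvector $\varphi$. The conductance of $R_j$ is at least $L^{-8}/2$, so the other eigenvalues are at most $1-4\rho$ by (F5). Let $B$ be the positive spectral part of $N-\varphi\varphi^T$. Then $N\preceq\varphi\varphi^T+B$ and $\|B\|\le1-4\rho$. Also
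$$B_{vv}^2\le(B^2)_{vv}\le(N^2)_{vv}=\sum_{u\sim v}\frac1{d(u)d(v)}\le L^{-192}.$$

Let $b_v$ be the columns of $B^{1/2}$, so that $\|b_v\|^2\le L^{-96}$. Apply (F6) to $(1_{v\in W}-p)b_vb_v^T$ with $\beta=L^{-96}$ and $\theta=p\rho$. With high probability the principal submatrix $B[W]$ satisfies
$$\|B[W]\|=\Big\|\sum_{v\in W}b_vb_v^T\Big\|\le p(1-3\rho).$$
The normalized adjacency matrix of $R_j[W]$ is obtained from $N[W]$ by scaling row and column $v$ by $\sqrt{d(v)/d_W(v)}$. Its second eigenvalue is therefore at most $(1-3\rho)/(1-\rho)\le1-2\rho$.

Fix a partition with these properties for all $W$ and $j$, and put $\ell=\lceil L^{19}\rceil$. The lazy random walk $P$ on $R_j[W]$, with stationary distribution $\pi$, satisfies
$$|P^i(x,y)/\pi(y)-1|\le m^2(1-\rho)^i\le1/2\qquad(i\ge\ell).\tag{2}$$
In particular, each $R_j[W]$ is connected, and $R_0$ has diameter at most $\ell+2$.

**Step 4: grouping paths.** Now let $J\supseteq R$ be given. By Lemma 4, $R_0$ has a dominating set of size $O(mL^{-96})$. By the diameter bound, this set lies in a subtree of order $o(m)$. Attach the odd vertices of $J$ to this tree and apply (F3). After discarding at most $\operatorname{odd}(J)+o(m)$ edges of $R_0$, the graph $J$ is Eulerian.

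Identify the parts with the points of the affine plane of order $q$. This plane has $q+1$ parallel classes, each consisting of $q$ disjoint lines. Assign every edge of $J$ outside $R_1\cup\dots\cup R_{q+2}$ to one line containing the parts of both its ends.

Consider a line in the $j$th parallel class, where $1\le j\le q+1$. For each of its parts $W$, use (F3) to add edges of $R_j[W]$ to the line's graph so that at most one vertex of $W$ has even degree. The graphs of different lines remain edge-disjoint. By (F1), each decomposes into at most $\nu=(1+o(1))m/(2q)$ paths. Over all lines, each vertex is an end of at most $2(q+1)$ paths.

For each parallel class, create $q\lceil\nu/(q-1)\rceil$ groups. Give each group one *free line* of the class, using all lines equally often. Each line is non-free for at least $\nu$ groups, so we can distribute its paths among these groups, at most one per group. The total number of groups is
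$$(1+o(1))\frac{q+1}{q-1}\cdot\frac m2.\tag{3}$$

A nonempty group consists of at most $q-1$ vertex-disjoint paths avoiding its free line. Order and orient them cyclically. For each pair $u,v$ of consecutive ends, request a *link*: a $u$–$v$ path with nonempty interior in a part $W$ of the free line. Use different parts for the different links of a group.

**Step 5: finding the links.** Work in $R_{q+2}$. Independently for each request $(u,v,W)$, choose uniformly random neighbours $u',v'\in W$ of $u,v$. Then take a lazy walk of length $2\ell$ in $R_{q+2}[W]$ from $u'$, conditioned to end at $v'$, and add the edges $uu'$ and $v'v$.

By (2), given $u',v'$, the law of the first half of the walk is at most three times that of an unconditioned walk from $u'$. By reversibility, the same holds for the reversed second half and $v'$.

The expected number of half-walks starting at $x\in W$ is at most
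$$2t\cdot2(q+1)L^{-191}\le L^{10}\le L^{-181}d_W(x).$$
The measure $d_W$ is stationary. Hence an edge inside a part is used at most $3\ell L^{-181}\le L^{-160}$ times in expectation. An edge between parts is used at most $4(q+1)L^{-191}\le L^{-160}$ times in expectation.

For a fixed request, the probabilities that it shares an edge with each other request thus sum to at most $(2\ell+2)L^{-160}<1/8$. By (F7), we can make the choices edge-disjoint. Shorten the walks to paths.

Each nonempty group is now a single cycle. The unused edges form an Eulerian subgraph of $R$, so (1) and (3) complete the proof. ∎

## 5. A single degree scale

**Proposition 10.** Fix $\varepsilon>0$ and a positive integer $M$, and let $a$ be a large integer. Let $H$ have $h$ vertices, and suppose that deleting some set of at most $ah$ edges leaves no cycle longer than $a^M$. Suppose every vertex outside $Y\subseteq V(H)$ has even degree at least $a^{200}$. Then $H$ decomposes into at most $(1/2+\varepsilon)h+4|Y|$ cycles and edges, together with a residual graph on at most $|Y|+\varepsilon h$ vertices.

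*Proof.* Asymptotics refer to $a\to\infty$, uniformly in $h$. Lemma 8 decomposes $H$ into expanders $Q$ and a graph $D$ with at most $a^2h$ edges. Let $T$ be the set of vertices of $D$-degree greater than $a^{12}$, so $|T|\le2ha^{-10}$.

Call a vertex *ordinary* if it is outside $Y\cup T$ and lies in exactly one $Q$. At most $|Y|+o(h)$ vertices are not ordinary.

Remove cycles longer than $a^3$ from $D$ while possible. There are at most $h/a$ of them. Orient the rest with outdegrees at most $a^3$, and discard the $o(h)$ edges with tail in $T$. The remaining edges with no ordinary end form the residual graph. The others are of two types:

1. edges from an ordinary tail to a head in $T$;
2. edges avoiding $T$ and having an ordinary end.

**Enlarging the expanders.** For $x\in T$, let $D(x,Q)$ be the set of type 1 edges with head $x$ and tail in $Q$. Whenever $|D(x,Q)|\ge a^5$, move these edges to $Q$, adding $x$ if necessary. Call the resulting graph $Q^+$.

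Each ordinary vertex has at most $a^3$ type 1 edges. By Hall's theorem, the new vertices have pairwise disjoint sets of $a^2$ neighbours in $Q$. Thus $|Q^+|\le(1+a^{-2})|Q|$.

Moreover, $Q^+$ is a $(\lambda/2,a/2)$-expander, where $\lambda=\log^{-2}a$. To see this, take a partition $A\cup Z\cup B$ with $u=\min(|A|,|B|)$ and $|Z|\le\lambda u/2$. If both $A$ and $B$ have at least $u/2$ vertices of $Q$, use the expansion of $Q$. Otherwise $A$, say, has fewer than $u/2$ old vertices and more than $u/2$ new ones. At most $u$ of their chosen neighbours lie outside $B$, so $e(A,B)\ge(a^2/2-1)u\ge au/2$.

For $|Q|>1$ we have $a\le|Q^+|\le6a^{M+1}$. Apply Lemma 9 to $Q^+$ with $\varepsilon/2$ and $\eta=1/(M+2)$, obtaining $R_Q$ of maximum degree at most $a$. Give $Q-E(R_Q)$ a balanced orientation. The out-edges of an ordinary vertex, of which there are at least $a^{199}$, are its spare edges.

**Type 2 edges.** At each non-ordinary vertex, pair these edges into paths of length two, discarding at most one. Apply Lemma 6 with $r=a^{12}$ to these paths and to the type 2 edges with two ordinary ends. This uses at most $|Y|+o(h)$ cycles and edges in all.

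**The remaining type 1 edges.** Apply Lemma 4 within each $Q$ to the unspent spare neighbourhoods, with $t=a^{12}$, obtaining sets $W_Q$. Put
$$\omega=\sum_Q|W_Q|\le4ha^{-12},\qquad X=T\cup\bigcup_QW_Q,\qquad k=a^3.$$
Discard the $o(h)$ remaining type 1 edges with tail in $X$. Represent every other such edge $vx$, with tail $v\in Q$, by the one-vertex path $v$. Its two lists are $\{vx\}$ and a set of $2k$ unspent spare edges from $v$ to $W_Q$. The lists can be chosen disjoint.

We verify $(*)$ with $z=a^5\omega$. Given $N>z$ of these paths, form a bipartite incidence graph by joining each path to the $2k$ pairs $(w,Q)$ given by its second list. Repeatedly delete paths of degree below $k$ and pairs of degree below $ka^5$. This deletes at most $kN+ka^5\omega<2kN$ edges, so a nonempty subgraph survives.

Consider the available pairs $xw$ arising from surviving incidences. Each $x$ that occurs has at least $k$ partners $w$. Each $w$ that occurs has at least $k$ partners $x$, because fewer than $a^5$ remaining type 1 edges go from a given $Q$ to a given $x$. So (F2) gives $(*)$.

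Lemma 5 with $r=a^3$ now yields at most $h/a$ cycles. They cover all but $a^6(a^5\omega+a^3|X|)=O(h/a)$ of the represented edges, and we discard the rest.

**Finishing.** Let $J_Q\supseteq R_Q$ be what remains of $Q^+$. Since $\sum|Q^+|=(1+o(1))h$, non-ordinary vertices occur at most $|Y|+o(h)$ times in these graphs. An ordinary vertex can be odd in $J_Q$ only if it meets one of the at most $|Y|+o(h)$ single edges used so far. Hence $\sum\operatorname{odd}(J_Q)\le3|Y|+o(h)$. Applying the conclusion of Lemma 9 to each $J_Q$ with $|Q|>1$ finishes the proof. ∎

## 6. Proof of Theorem 1

In this section the constants in $O(\cdot)$ are absolute.

**Proposition 11.** For every $\varepsilon\in(0,1/2)$ there is $\delta$ such that every $n$-vertex Eulerian graph of minimum degree at least $\delta$ decomposes into $n/2+O(\varepsilon n)$ cycles and edges, together with a residual graph on $O(\varepsilon n)$ vertices.

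*Proof.* Put $k=\lceil1/\varepsilon\rceil$, $K=1000$ and $M=3K^k$. Choose an integer $\alpha$ large in terms of $\varepsilon$, and then an integer $t$ large in terms of $\alpha$ and $\varepsilon$. Set $\delta=t^2$.

**Preparation.** Lemma 4 gives a set $W_0$ with $|W_0|\le3n/t$ such that every other vertex has at least $t$ neighbours in $W_0$. Choose $8(k+1)$ edges to $W_0$ at each vertex outside $W_0$, and let $F$ be the set of chosen edges.

While possible, remove a cycle $C$ that uses no edge of $F$ and satisfies $\sum_{v\in C}d(v)^{-2}\ge k$, where $d$ is the current degree. Over the whole process a vertex contributes at most $\sum_{j\ge1}(2j)^{-2}<1$. So at most $\varepsilon n$ cycles are removed.

From now on $G$ is the resulting Eulerian graph, and $d$ is its fixed degree function. If a cycle $C$ of $G-F$ has an end of degree below $A$ on every edge, then at least half its vertices have degree below $A$. Hence
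$$|C|<2kA^2.\tag{4}$$
Give $F$ and $G-F$ balanced orientations separately. Each vertex $v$ has outdegree at least $d(v)/2-1$. Each vertex outside $W_0$ has $4(k+1)$ out-edges in $F$.

For $0\le j<k$, consider the sequence $a_1=\alpha^{K^j}$, $a_{i+1}=a_i^{K^k}$, and the sets
$$B_i=\{v:a_i\le d(v)<a_i^K\}.$$
These sets are disjoint over all $i$ and $j$, so we can fix $j$ with $\sum_i|B_i|\le\varepsilon n$. Note that $\sum_i1/a_i\le\varepsilon$. Define the scales
$$V_0=\{v:d(v)<a_1\},\qquad V_i=\{v:a_i\le d(v)<a_{i+1}\}\quad(i\ge1).$$
Put $r_i=a_i^6$. Let $T_i$ be the set of vertices with more than $r_i$ neighbours of degree below $a_i$, so $|T_i|\le na_i^{-5}$. Finally, let
$$P_i=\{v:d(v)\ge a_i^K\}\setminus T_i.$$

We process the scales in increasing order, up to the last nonempty one. Step $i$ uses up all remaining edges meeting $V_i$: some go into a graph $H_i$, and the others into cycles and single edges. Any other edge used in step $i$ is spent by its tail.

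**Step 0.** Put $X_0=W_0\cup T_1$. The edges that meet $V_0$ and avoid $X_0$ form a graph of maximum degree at most $r_1$. Decompose it into paths by (F1).

On each path mark consecutive disjoint blocks of $r_1$ interior vertices, leaving fewer than $r_1$ over. Each vertex lies in at most $r_1$ blocks, so the blocks have distinct representatives by Hall's theorem. Cut the paths at these representatives. Now every path has at most $2r_1$ vertices, and each vertex is an end of at most four paths.

Give each end a list of $k+1$ of its out-edges in $F$, and apply Lemma 5 with $X=W_0$. We obtain at most $2n/k$ cycles. Discard the unassembled paths, which have at most $(2r_1)^3k|W_0|\le\varepsilon n$ edges. Each vertex has spent at most four out-edges.

Next discard the remaining edges meeting $V_0\cap X_0$, of which there are at most $a_1|X_0|$. The other remaining edges meeting $V_0$ form a bipartite graph between $V_0\setminus X_0$ and $X_0$. A vertex of $V_0\setminus X_0$ is odd in this graph only if it meets a discarded edge. Discard one more edge at each such odd vertex, and call the result $H_0$. Lemma 7 gives
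$$f(H_0)\le|V_0|/2+n/a_1+5a_1^4|X_0|=|V_0|/2+O(\varepsilon n).\tag{5}$$

**Step $i\ge1$.** Each vertex will spend at most $r_{i+1}+a_i$ out-edges in this step. By induction, it has spent at most $2r_i$ before the step and at most $2r_{i+1}$ after it.

A vertex of $P_s$ has at least $a_s^K/2-1-r_s$ out-edges to vertices of degree at least $a_s$. It follows that:

- at the start of the step, each vertex of $P_i$ has at least $a_i^{999}$ unused out-edges;
- throughout the step, each vertex of $P_{i+1}$ has at least $a_{i+1}^{999}$ unused out-edges to vertices of degree at least $a_{i+1}$. These are its spare edges.

By Lemma 4 there is a set $W_i$ with $|W_i|\le3na_i^{-300}$ such that every vertex of $U_i=(V_i\cap P_i)\setminus W_i$ has at least $a_i^{300}$ unused out-edges to $W_i$. These are its spare edges.

Call an unused edge *crossing* if it joins $V_i$ to $P_{i+1}\setminus W_i$. No spare edge is crossing. At each vertex of $V_i$, pair the crossing edges into paths of length two, leaving at most one unpaired. Each vertex lies on at most $r_{i+1}$ of these paths. Lemma 6 with $r=r_{i+1}$ covers them using at most $n/r_{i+1}$ cycles and edges.

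Discard the unpaired crossing edges at $V_i\setminus U_i$. There are at most $|B_i|+|T_i|+|W_i|$ of them. Let $S_i\subseteq P_{i+1}$ be the set of vertices meeting more than $a_i$ of the remaining crossing edges, so $|S_i|\le n/a_i$. Lemma 6 with $r=a_i$ covers the remaining crossing edges that avoid $S_i$, using at most $n/a_i$ cycles and edges.

Let $H_i$ consist of all edges meeting $V_i$ that are still unused. Take its vertex set to be $V_i\cup X_i$, where
$$X_i=B_{i+1}\cup T_{i+1}\cup W_i\cup S_i.$$
This set contains all ends of these edges, since a vertex of degree at least $a_{i+1}$ outside $P_{i+1}$ lies in $B_{i+1}\cup T_{i+1}$.

**Counting.** Outside the graphs $H_i$ we have used $O(\varepsilon n)$ cycles and edges. Also $\sum_{i\ge0}|X_i|=O(\varepsilon n)$. Let $Z$ consist of $B_1$, all the sets $X_i$, and the ends of all single edges used outside the graphs $H_i$. Then $|Z|=O(\varepsilon n)$.

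For $i\ge1$, a vertex of $V_i\setminus Z$ lies in $U_i$, so its degree in $H_i$ is at least $a_i^{300}-a_i$. All its edges outside $H_i$ lie in removed cycles, so this degree is even. By (4), $H_i-F$ has no cycle longer than $a_{i+1}^3=a_i^M$. Moreover, $H_i$ contains at most $8(k+1)|H_i|\le a_i|H_i|$ edges of $F$.

Thus Proposition 10 applies to $H_i$ with $a=a_i$ and $Y_i=V(H_i)\cap Z$. We have
$$\sum_{i\ge1}|Y_i|\le|Z|+\sum_{i\ge1}|X_i|=O(\varepsilon n),\qquad\sum_{i\ge1}|H_i|\le n-|V_0|+O(\varepsilon n).$$
Summing its conclusions and adding (5) proves the proposition. ∎

*Proof of Theorem 1.* First fix $\varepsilon$ so small that Proposition 11 gives at most $n$ cycles and edges and a residual graph on at most $n/2$ vertices. Let $\delta\ge3$ be the corresponding constant. We prove by induction that $f(G)\le\delta|G|$ for every Eulerian $G$.

If some vertex has degree below $\delta$, remove fewer than $\delta$ cycles to isolate it, and delete it. Otherwise apply Proposition 11, and split the residual graph into a forest and an Eulerian graph. This gives $f(G)\le n+n/2+\delta n/2\le\delta n$. It follows that $f(H)=O(|H|)$ for every graph $H$.

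For arbitrary $\varepsilon$, the residual graph in Proposition 11 therefore costs $O(\varepsilon n)$. After rescaling $\varepsilon$, there is $d$ such that $(1/2+\varepsilon)n$ cycles suffice whenever the minimum degree is at least $d$.

For a general Eulerian graph, attach a copy of $K_{2d+1}$ at each vertex of degree below $d$, adding $2d$ new vertices each time. A cycle decomposition of the enlarged graph contains one of the original graph. This gives the stated bound. ∎

## 7. Proof of Theorem 2

Here asymptotics refer to the minimum degree $\delta$ of $G$ tending to infinity. After deleting at most $3n$ edges, at most $6n/(\delta-d)$ vertices have degree below a fixed $d$. So Theorem 1 gives:

$(\dagger)$ every Eulerian graph obtained from $G$ by deleting at most $3n$ edges decomposes into at most $(1/2+o(1))n$ cycles.

Part (a) follows by deleting a forest as in (F3).

For (b) we use the cycle double cover theorem [13]: every bridgeless graph has a cycle double cover. We may assume $G$ is connected.

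**A small bridgeless subgraph.** Apply Lemma 4 to the neighbourhoods in $G$ with $t=\lfloor\sqrt\delta\rfloor$, obtaining $W$. Since $W$ is dominating, it lies in a subtree of order at most $3|W|$: repeatedly merge two components by a path with at most two interior vertices. Extend this subtree to a spanning tree by attaching leaves. For each edge of the small tree, add a fundamental cycle containing it. Each such cycle adds at most three edges to the small tree. We obtain a connected bridgeless graph $K_0$ containing $W$, with $O(|W|)$ edges.

**Correcting most parities.** Among the edges between $W$ and $V(G)\setminus V(K_0)$, take a maximal forest $\Psi$ subject to all degrees outside $W$ being at most two. Fewer than $|W|$ vertices outside $W$ have $\Psi$-degree two. Call the other vertices outside $K_0$ *good*. By maximality, a good vertex lies in the same component of $\Psi$ as all its neighbours in $W$.

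Regard the good vertices of odd degree in $G$ as one-vertex paths. Apply Lemma 5 with $X=W$, $r=1$, $k=\lfloor\sqrt t\rfloor$ and lists of size $k+1$ avoiding $\Psi$. This gives a union $C$ of $o(n)$ edge-disjoint cycles through all but $o(n)$ of these vertices.

Add every odd vertex outside $K_0\cup C$ to $K_0$, using two edges to $W$ that are not in $\Psi$. The resulting graph $K$ is connected and bridgeless, with $o(n)$ edges. Split $E(C)$ into $J_1,J_2$, each containing one of the two edges at every vertex of $C$ outside $W$.

**The cover.** Let $G^*=G-E(K)-E(C)$. All odd vertices of $G^*\cup J_1$ lie in $K$. Since $\Psi\subseteq G^*$, the components of $G^*\cup J_1$ and $G^*$ have the same vertex sets. By (F3) there is a forest $\Phi\subseteq G^*$, with all leaves in $K$, such that
$$D_1=(G^*-E(\Phi))\cup J_1$$
is Eulerian. Then $D_2=(G^*-E(\Phi))\cup J_2$ is Eulerian too, being the symmetric difference of $D_1$ and $C$.

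The graph $K\cup\Phi$ is bridgeless, and its cycle space has dimension at most $e(K)$. Suppressing its degree-two vertices leaves $O(e(K))$ edges, so any cycle double cover of it has $o(n)$ cycles. Every other edge of $G$ lies in exactly two of $D_1,D_2,C$. Applying $(\dagger)$ to $D_1$ and $D_2$ gives a double cover with at most $(1+o(1))n$ cycles. ∎

## 8. Proof of Theorem 3

**Lemma 12.** A union of $j$ edge-disjoint cycles with a common vertex decomposes into $j+O(\sqrt j)$ paths.

*Proof.* While some nonempty subfamily decomposes into as many paths as it has cycles, remove it. Orient the remaining cycles, and write $v_C$ for the successor of $v$ on $C$.

We claim that if a nonempty subfamily $\mathcal D$ has a common vertex $v$, then some $v_C$ with $C\in\mathcal D$ lies on every cycle of $\mathcal D$. Otherwise choose $\pi(C)\in\mathcal D$ avoiding $v_C$, for each $C\in\mathcal D$. Along a cyclic orbit of $\pi$, move the edge $vv_C$ from $C$ to $\pi(C)$. Every cycle in the orbit becomes a path, a contradiction.

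Suppose $j'\ge1$ cycles remain. We grow a path from their common vertex $v_0$, maintaining a subfamily of cycles through its last vertex. At $v_i$, drop from the subfamily the at most $i$ cycles whose successor of $v_i$ is already on the path. Use the claim to choose $v_{i+1}$, and drop the cycle supplying the new edge.

This produces a path with at least $\lfloor\sqrt{j'}\rfloor$ edges, all from different cycles. Deleting these edges turns those cycles into paths, at the cost of one extra path. After $O(\sqrt j)$ repetitions no cycles remain. ∎

*Proof of Theorem 3.* Let $x_1,\dots,x_\gamma$ dominate $G=G_0$. Obtain $G_i$ from $G_{i-1}$ by deleting the edges from $x_i$ to its even-degree neighbours. Every $G_{i-1}$-neighbour of $x_i$ is odd in $G_i$. Each vertex outside the dominating set eventually becomes odd and stays odd. By (F1), $G_\gamma$ decomposes into at most $(n+\gamma)/2$ paths.

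We restore the deleted edges in reverse order by Lovász's construction [10]. Suppose $G_i$ is decomposed into paths and cycles, and put $x=x_i$. For each $G_{i-1}$-neighbour $y$ of $x$, choose a path $P_y$ ending at $y$. If $P_y$ contains $x$, let $\sigma(y)$ be the vertex preceding $x$ when $P_y$ is traversed from $y$.

The partial map $\sigma$ is injective, and its values are $G_i$-neighbours of $x$. So the sequences $y,\sigma(y),\sigma^2(y),\dots$, started from the deleted edges $xy$, are disjoint and terminate. For every vertex $y$ in these sequences, add $xy$ to $P_y$, and remove $x\sigma(y)$ from $P_y$ if $\sigma(y)$ is defined. A path containing $x$ remains a path. A path avoiding $x$ becomes a path or a cycle through $x$. We obtain a decomposition of $G_{i-1}$ of the same size.

Thus $G$ decomposes into at most $(n+\gamma)/2$ paths and cycles, with each cycle containing some $x_i$. Assign each cycle to one such $x_i$, and suppose $x_i$ receives $j_i$ cycles. Lemma 12 converts all cycles into paths at an additional cost of $O(\sum_i\sqrt{j_i})=O(\sqrt{n\gamma})$.

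The second assertion follows from the standard bound $n(1+\log(\delta+1))/(\delta+1)$ on the domination number. ∎
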